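# An Arbitrarily Weak Impurity Cuts the Heisenberg Chain in Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the loop representation of the spin-½ Heisenberg antiferromagnet with one coupling changed from $1$ to $J$. For every $J\neq1$ we show that this bond becomes a wall in the scaling limit, as predicted by Kane–Fisher and Eggert–Affleck.

## 1 Introduction

The antiferromagnetic Heisenberg chain is given by the Hamiltonian
$$H=\sum_x J_x\,\mathbf S_x\cdot\mathbf S_{x+1},\qquad J_x>0,$$
where the $\mathbf S_x$ are spin-½ operators. Its ground state has a space-time representation by random loops [AN94]. One puts Poisson points of intensity $J_x/2$ on vertical lines, draws the loops they define, and gives weight $2$ to each loop.

With weight $\sqrt2$ the same construction describes the quantum Ising chain, whose interface converges to $\mathrm{SLE}_{16/3}$ [Li16]. On the square lattice, conformal invariance has recently been obtained for weight $2$ [ADHLM26a, ADHLM26b], and for all weights in $[1,2]$ in [OAI26].

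One of the main things physicists want from conformal invariance of a quantum chain is to know what an impurity does to it. Kane and Fisher [KF92] predicted that in a wire with repulsive interactions, any scatterer, however weak, is perfectly reflecting at low energy. Eggert and Affleck [EA92] worked out this prediction for the Heisenberg chain with one modified coupling. To our knowledge it has not been proved for any interacting lattice chain. We prove it for the Heisenberg chain. Here is an informal statement; the precise one is Theorem 2.4.

**Theorem.** *Let $J_0=J\ne1$, and let all other couplings be $1$. Loops of size $R$ pass through the line of the impurity with probability at most $R^{-1+o(1)}$, and an infinite cluster appears along that line. The total spin on one side of the impurity has bounded variance. For a suitable parity of $L$, the chain with $L$ spins on each side has a gap of at most $L^{-2+o(1)}$.*

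For $J=1$, such loops exist with probability bounded below, there is no infinite cluster, and the variance diverges with $L$. By Kubo's formula the variance equals $\int G(\omega)\,d\omega/\pi\omega$, where $G$ is the spin conductance of the bond. Its boundedness is thus a form of the statement that the conductance vanishes at zero frequency.

We also deduce that dilute random impurities destroy the symmetry between space and time. At small density $p$, the dynamical exponent is at least $c\log(1/p)$ (Corollary 2.5).

The prediction rests on two perturbative computations.

- Near $J=1$ the impurity is an operator of dimension $1/2$, so its effect grows with the scale.
- Near $J=0$ tunnelling between the two halves has dimension $2$, so its effect decreases.

The difficulty is to exclude a partially transparent limit between these regimes. Such limits do occur for the Ising model [Bar79, MP80], so positive association and crossing estimates alone cannot exclude them. We use an exact identity, valid for loop weight $2$, which shows that an interface visits the line of the impurity about as rarely as it visits a wall. We then show that a partially transparent line would be visited polynomially more often.

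The exponents $1$ and $2$ above are the predicted ones, but we prove only upper bounds. The method does not cover the anisotropic XXZ chain. For random impurities it does not reach the full random singlet picture of [Fis94].

The paper is organized as follows.

- Section 2 defines the model, collects crossing estimates and states the results.
- Section 3 studies the homogeneous chain near a wall.
- Section 4 proves the identity.
- Section 5 proves that the impurity decouples the two halves.

**Bibliographical remark.** We use two substantial inputs: the RSW property of the quantum random-cluster model [DLM18], and the convergence of the mean height of the six-vertex model [ADHLM26a]. The commutator in Section 4 is the standard one for the Yangian generator [Ber93]. It is a Hamiltonian relative of the parafermionic relations used in [BDS15, DST17]. The principle that crossing estimates force a curve to be rough goes back to [AB99].

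## 2 Preliminaries

### 2.1 Loop representation

The *column* $x\in\mathbb Z$ is the line $\{x\}\times\mathbb R$, and column $0$ is the *axis*. The spin $\mathbf S_j$ is carried by the *strand* $\{j-\frac12\}\times\mathbb R$. We write $\Lambda_r=[-r,r]^2$, and $\Lambda_r(z)$ for its translate centred at $z$.

A configuration is a locally finite set of *marks* on the columns. A mark at $(x,t)$ cuts the strands $x$ and $x+1$ and reconnects them by two horizontal segments, one just below $t$ and one just above. The strands then form loops. The measure is the Poisson process of intensity $J_x/2$ on column $x$, reweighted by $2^{\#\text{loops}}$.

Colour the columns by parity. A mark cuts its own column and joins the two neighbouring columns by a bridge. This defines paths and clusters of each colour. The loops are the boundaries between clusters, and never cross a coloured path.

For either colour, the measure is the continuum random-cluster measure with $q=4$. It is critical when $J_x\equiv1$, which we call the *homogeneous* case. We use freely the FKG inequality, the domain Markov property, and monotonicity in the boundary conditions and in the couplings [AKN93, BG09].

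Let $H_{[a,b]}=\sum_{a<x<b}J_x\mathbf S_x\cdot\mathbf S_{x+1}$. Let $\phi_{[a,b]}$ be the corresponding measure on the strip $[a,b]\times\mathbb R$. The columns $a$ and $b$ carry no marks and are called *walls*. The link with the ground state is as follows [AN94].

If $b-a$ is even, the ground state is a unique singlet, with energy $E_0$. For $M_x=\sum_{a<j\le x}S^z_j$,
$$\langle M_xe^{-t(H-E_0)}M_x\rangle=\tfrac14\,\mathbb E\,\#\{\text{loops surrounding }(x,0)\text{ and }(x,t)\}.\tag{2.1}$$

If $b-a$ is odd, the walls have different colours. An infinite *interface* $\gamma$ separates their clusters. Let $p_j$ be the probability that $\gamma$ runs along strand $j$ at time $0$. In the ground state with total $S^z=\frac12$,
$$\langle S^z_j\rangle=\tfrac12(-1)^{j-a-1}p_j .\tag{2.2}$$

### 2.2 Crossing estimates

From now on $J_0=J\neq1$ and $J_x=1$ for $x\ne0$, unless stated otherwise. We call *white* the colour favoured by the impurity. These are the even columns if $J<1$ and the odd columns if $J>1$. The other colour is *black*. Let $\phi$ be the infinite-volume measure with white boundary conditions. Constants $c,C>0$ may depend on $J$ and on the small exponents $\eta,\varepsilon$.

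**Theorem 2.1 (RSW property [DLM18]).** *Consider the homogeneous model and a rectangle $Q$ contained in the interior of a rectangle $Q'$. There is $c>0$ such that, for large $s$, the rectangle $sQ$ is crossed in a given direction by a given colour with probability at least $c$, whatever the configuration outside $sQ'$. The same holds for translates.*

By monotonicity, this remains true in the presence of the impurity for white crossings. It also holds for black crossings when $sQ'$ avoids the axis, and for crossings that end on a wall of their own colour.

Stacking white horizontal crossings gives the following bound, for any interval $I$ of length $Kr$:
$$\mathbb P\big(\text{a black path crosses }[-r,r]\times I\text{ vertically}\ \big|\ \text{outside of }[-2r,2r]\times I\big)\le Ce^{-cK}.\tag{2.3}$$

**Lemma 2.2.** *Let $D\subset D'$, and let $A$ be a black-increasing event depending on $D$. Suppose that, given any configuration in $D$ and outside $D'$, with probability at least $\delta$ a connected white set separates $D$ from the complement of $D'$. This set may include part of a white wall. Then the probabilities of $A$ under any two boundary conditions on $D'$ differ by a factor of at most $1/\delta$.*

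*Proof.* Requiring the white set in addition to $A$ loses at most a factor $\delta$. Given the outermost such set, $A$ is at most as likely as in $D'$ with white boundary conditions. These are the least favourable boundary conditions for $A$. ∎

An *$r$-passage* is a black path in the strip $|x|\le r$ that joins its two sides. Set
$$a(r)=\phi\big(\text{some $r$-passage meets }[-r,r]\times[0,r]\big).$$
For $K\ge2$, let $A_r^K$ be the event that some $r$-passage meeting this rectangle is contained in $\Lambda_{Kr}$.

**Lemma 2.3.** *Given any configuration outside $\Lambda_{2Kr}$,*
$$c\,\big(a(r)-Ce^{-cK}\big)\le\mathbb P(A_r^K)\le C\,a(r).$$

*Proof.* By (2.3), $a(r)-Ce^{-cK}\le\phi(A_r^K)\le a(r)$. Apply Lemma 2.2 with a white circuit in $\Lambda_{2Kr}\setminus\Lambda_{Kr}$. ∎

### 2.3 Main result

**Theorem 2.4.** *Let $J>0$, $J\ne1$ and $\varepsilon>0$.*

1. *For all $R\ge2$, $a(R)\le CR^{-1+\varepsilon}$.*
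2. *With positive $\phi$-probability, the white cluster of a given point on a white column is infinite.*
3. *In the ground state of $H_{[-L,L]}$, the quantity $\langle(\mathbf S_1+\dots+\mathbf S_L)^2\rangle$ is bounded uniformly in $L$.*
4. *Let $L$ be odd if $J<1$ and even if $J>1$. Then the spectral gap of $H_{[-L,L]}$ is at most $CL^{-2+\varepsilon}$.*

**Corollary 2.5.** *Fix $J\neq1$. Let the couplings be independent, equal to $J$ with probability $p$ and to $1$ otherwise. There are $c,p_0>0$ such that for $0<p\le p_0$, the gap of $H_{[0,L]}$ is at most $L^{-c\log(1/p)}$, with probability tending to $1$ as $L\to\infty$ along even integers.*

## 3 The homogeneous chain near a wall

In this section all couplings equal $1$, and column $0$ is a white wall. Shifting by one column exchanges the colours, so the results hold for both.

For $1\le s\le\rho$, let $\pi(s,\rho)$ be the probability that a black path crosses the half-annulus $(\Lambda_\rho\setminus\Lambda_s)\cap\{x\geq0\}$ from its inner to its outer boundary, under black boundary conditions on both. This bounds the probability of the same event under any conditioning outside the half-annulus.

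**Proposition 3.1.** *For every $\eta>0$, $\pi(s,\rho)\le C(s/\rho)^{1-\eta}$.*

### 3.1 Position of the interface

For $L$ odd, let $u_L(x)$ be the $\phi_{[0,L]}$-probability that $(x,0)$ lies on the black side of $\gamma$.

**Lemma 3.2.** *If $x/L\to\xi\in(0,1)$, then $\limsup u_L(x)\le C\xi$.*

*Proof.* We first identify $u_L$ with a square-lattice quantity. Take $L$ vertical lines, and horizontal lines joined in consecutive pairs at their left and right ends. Split each vertex in one of the two non-crossing ways, and give weight $2$ to each loop. This is the critical random-cluster model with $q=4$ in a strip with Dobrushin boundary conditions.

Its double-row transfer matrix commutes with $H_{[0,L]}$ [Skl88]. Let both operators act on planar pairings of the strands with one unpaired strand. After adding a constant to $-H$, both are primitive nonnegative matrices. They therefore have the same Perron vector $\psi$.

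In both models, the pairings $\alpha,\beta$ induced below and above a horizontal line have a joint law proportional to $\psi(\alpha)\psi(\beta)2^{\#\text{loops}(\alpha,\beta)}$. The pair $(\alpha,\beta)$ determines the side of $\gamma$ on which a point of the line lies. Hence $u_L(x)$ is the same in the two models.

In the lattice model, restrict to a square of side $L$ centred at height $0$, and make its top, bottom and right sides black. By monotonicity, this can only increase the probability that the point is on the black side.

Now orient the loops uniformly and independently. This gives the six-vertex model with weights $(1,1,2)$, whose height function equals $0$ on the white side of the square and $1$ on the three others. The probability that the point is on the black side is its mean height.

We use the following result of [ADHLM26a] (the theorem "Scaling limit in even domains"; its full-plane hypothesis at these weights is proved in [DKLM26]). Consider simply connected, piecewise even/odd domains converging in the Carathéodory sense, with piecewise constant boundary heights whose jumps are $\pm1$. Then the height correlations converge to those of the Gaussian free field. In particular, the mean height converges to the harmonic extension of the boundary values.

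The limit in our case is the harmonic measure of three sides of the unit square, seen from the point at distance $\xi$ from the middle of the fourth. This is at most $C\xi$. ∎

### 3.2 Proof of Proposition 3.1

Let $\phi^+$ be the half-plane measure with white boundary conditions. For black connections, put
$$g_s(\lambda)=\phi^+\big(\Lambda_s\leftrightarrow\{x\ge\lambda s\}\big),\qquad f_s(\lambda)=\phi^+\big(\Lambda_s\leftrightarrow\partial\Lambda_{\lambda s}\big).$$

Let $\lambda\ge5$. To bound $g_s(\lambda)$, place a black wall near $\lambda s$ and move the white wall to about $-4s$. Both changes favour black. By FKG and RSW, we may then require a black circuit in $\Lambda_{2s}\setminus\Lambda_s$ at constant cost. If this circuit is connected to the black wall, the origin is on the black side of the interface. Lemma 3.2 therefore gives
$$\limsup_{s\to\infty}g_s(\lambda)\le C/\lambda .$$
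This is trivially true for $\lambda<5$ as well.

A black path from $\Lambda_s$ to $\partial\Lambda_{2\lambda s}$ either reaches $x\ge\theta\lambda s$, or crosses vertically a rectangle of width $\theta\lambda s$ and height $\lambda s$ lying outside $\Lambda_{\lambda s}$. For a small fixed $\theta$, estimate (2.3) gives
$$f_s(2\lambda)\le g_s(\theta\lambda)+\tfrac14f_s(\lambda).$$
By induction over dyadic $\lambda$, we get $\limsup_sf_s(\lambda)\le C/\lambda$.

Apply Lemma 2.2 with two white arcs attached to the wall, one in $\Lambda_{2s}\setminus\Lambda_s$ and one in $\Lambda_{\lambda s}\setminus\Lambda_{\lambda s/2}$. It gives $\pi(s,\lambda s)\le Cf_{2s}(\lambda/4)$. So for a large fixed $\lambda$ and all large $s$, we have $\pi(s,\lambda s)\le\lambda^{-1+\eta}$. We conclude by the submultiplicativity $\pi(s,\rho)\le\pi(s,s')\,\pi(s',\rho)$. ∎

## 4 A sum rule for the interface

**Proposition 4.1.** *Let $a<0<b$ with $b-a$ odd. Under $\phi_{[a,b]}$,*
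$$|1-J|\,(p_0+p_1)=|p_{a+1}-p_b| .$$

*Proof.* Let $Y=\sum_{i<j}(\mathbf S_i\times\mathbf S_j)^z$. Apart from the term $(i,j)=(x,x+1)$, the operator $Y$ involves the spins $x$ and $x+1$ only through their sum. This sum commutes with $\mathbf S_x\cdot\mathbf S_{x+1}$.

On the span of $|{\uparrow\downarrow}\rangle$ and $|{\downarrow\uparrow}\rangle$ we have, in terms of Pauli matrices,
$$\mathbf S_x\cdot\mathbf S_{x+1}=\tfrac12\sigma^1-\tfrac14,\qquad(\mathbf S_x\times\mathbf S_{x+1})^z=-\tfrac12\sigma^2,\qquad S^z_x-S^z_{x+1}=\sigma^3 .$$
The last two operators vanish on parallel spins. Hence
$$2i\,[H_{[a,b]},Y]=\sum_{a<x<b}J_x\,(S^z_x-S^z_{x+1})=S^z_{a+1}-S^z_b+(J-1)(S^z_0-S^z_1).$$
The left-hand side has zero expectation in the ground state. Now use (2.2). The spins $a+1$ and $b$ carry the same sign, and the spins $0$ and $1$ carry opposite signs. ∎

**Corollary 4.2.** *Under $\phi_{[-L,L+1]}$, the expected number of crossings of $\{0\}\times[0,3L]$ by $\gamma$ is at most $CL^\eta$, for every $\eta>0$.*

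*Proof.* Suppose $\gamma$ runs along a strand next to a wall at time $0$. Its other side then carries a path of the colour opposite to that wall, reaching distance $L/2$. The couplings in this region equal $1$. So by Proposition 3.1, $p_{-L+1}$ and $p_{L+1}$ are at most $CL^{-1+\eta}$. By Proposition 4.1, the same holds for $p_0+p_1$.

The interface crosses the axis only at marks, at most twice per mark. Adding a mark at $(0,t)$ multiplies the weight by at most $2$. The new interface can use this mark only if the old one ran along strand $0$ or $1$ at time $t$. By the Mecke formula for Poisson processes, the expected number of crossings per unit time is at most $2J(p_0+p_1)$. ∎

## 5 Decoupling theorem

### 5.1 The axis cannot be transparent at all scales

**Proposition 5.1.** $\liminf_{r\to\infty}a(r)=0$.

*Proof.* Assume the contrary. We show that under $\phi_{[-L,L+1]}$ the expected number of crossings of $\{0\}\times[0,3L]$ is at least $cL^b$ for some $b>0$. This contradicts Corollary 4.2.

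We explore $\gamma$ from bottom to top. To be precise, one works in a tall finite rectangle with Dobrushin boundary conditions. All estimates are uniform in its height.

*Step 1: both colours can cross the axis.* By Lemma 2.3, for a large fixed $K$ and all large $r$, the event $A_r^K$ has probability at least $c$ given the outside of $\Lambda_{2Kr}$.

A passage in $\Lambda_{Kr}$ meets every black vertical crossing of $[r/2,r]\times[-Kr,Kr]$, and similarly on the left. These rectangles avoid the axis. By FKG, the passage can thus be prolonged to the left and to the right at constant cost. Taking $r$ to be a small multiple of $s$, we see that Theorem 2.1 now holds for horizontal crossings of both colours in rectangles that straddle the axis.

*Step 2: the interface leaves room along the axis.* Consider the scales $s\in8^{\mathbb N}\cap[L^{1/4},L^{1/2}]$. Their number $k$ is of order $\log L$. Fix a small $\theta>0$.

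For an integer $t_0$, call the scale $s$ *good* if there is a point $w\in\{0\}\times[t_0+s+1,\,t_0+2s]$ such that a white circuit surrounds $\Lambda_{\theta s}(w)$ inside $\Lambda_{2\theta s}(w)$. The interface then avoids $\Lambda_{\theta s}(w)$.

At each scale we can try at least $1/(20\theta)$ points $w$. The boxes $\Lambda_{3\theta s}(w)$ can be taken disjoint, also across scales. By RSW, the probability that fewer than $k/2$ scales are good is at most $2^k(1-c)^{k/(40\theta)}$. We fix $\theta$ so that this is at most $L^{-2}$. With probability $1-o(1)$, every integer $t_0\in[0,3L]$ then has at least $k/2$ good scales.

*Step 3: one record produces another.* A *record* is a crossing of $\{0\}\times(0,\infty)$ by $\gamma$ that is higher than all earlier ones. Stop the exploration at a record $z=(0,t)$, and call the explored curve the *past*.

The half-axis above $z$ is disjoint from the past. Together they split the strip into a left part and a right part. In each part, the boundary along the past is wired in the colour of that part's wall. The interface continues into one of the parts. Call it $\Pi$, and let $\mathfrak c$ be its colour. By symmetry of the argument, we take $\Pi$ to be the left part.

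Say that the past *leaves room* at scale $s$ if it avoids a box $\Lambda_{\theta s}(w)$ with $w=(0,t+s')$ and $s\le s'\le2s$. Suppose it does. Follow the square $\partial\Lambda_{s'}(z)$ counterclockwise from $(\theta s/4,\,t+s')$ to $(3\theta s/4,\,t+s')$. Let $\mathcal T$ be the $(\theta s/10)$-neighbourhood of this arc. The tube $\mathcal T$ starts in the free box, crosses the axis into $\Pi$, goes around $z$, and ends in the free box.

By Step 1 and FKG, under any boundary conditions on $\mathcal T$, a path of colour $\mathfrak c$ runs along $\mathcal T$ from near one end to near the other with probability at least $c_1>0$. Any such path meets the past, because the past goes from $z$ to infinity and avoids the free box.

Let $\Omega$ be the component of $\mathcal T$ minus the past that contains the start of the tube. The tube meets the half-axis above $z$ only inside the free box. Hence every part of $\partial\Omega$ on the past is seen from $\Pi$, and is wired in colour $\mathfrak c$.

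Condition on the past and on the configuration outside $\mathcal T$. The law in $\Omega$ then dominates, for colour $\mathfrak c$, the restriction to $\Omega$ of the measure on $\mathcal T$ with the least favourable boundary conditions. So with conditional probability at least $c_1$, a path of colour $\mathfrak c$ inside $\Pi$ joins the past to the half-axis at a height of at most $t+3s$.

This path separates $z$ from time $+\infty$ in $\Pi$, and the interface cannot cross it. The next record therefore has height at most $t+3s$.

Tubes of different scales are disjoint. If the past leaves room at $k/2$ scales, it follows that
$$\mathbb P\big(\text{the next record is not below }t+3\sqrt L\ \big|\ \text{past}\big)\le(1-c_1)^{k/2}\le L^{-2b}\tag{5.1}$$
for some fixed $b\in(0,\frac14)$.

*Step 4: counting.* By Step 1, with probability at least $c$ the following two events both occur:

- the left wall is joined to the axis, in its own colour, at heights within $(0,L)$;
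- the right wall is joined to the axis, in its own colour, at heights within $(L,2L)$.

The interface must then pass between the two paths, so the first record has height at most $2L$.

On the event of Step 2, the past leaves room at $k/2$ scales at every record below $3L$. Apply (5.1) to the first $\lfloor L^b\rfloor$ records and take a union bound. With probability at least $c-o(1)$, there are $\lfloor L^b\rfloor$ records below $2L+3L^{b+1/2}\le3L$. ∎

### 5.2 A finite-size criterion

**Proposition 5.2.** *For every small $\eta>0$ there is $\alpha_0>0$ with the following property. If $a(r)\le\alpha\le\alpha_0$ and $1\le M\le\alpha^{-1/3}$, then*
$$a(Mr)\le\alpha^{1-4\eta}/M .$$

*Proof.* Put $R=Mr$ and $K=\alpha^{-\eta}$. By (2.3), outside an event of probability at most $CKMe^{-cK}$, the following two statements hold:

- every $R$-passage meeting $[-R,R]\times[0,R]$ is contained in $\Lambda_{KR}$;
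- no black path in $[-r,r]\times[-3KR,3KR]$ has vertical extent $Kr/2$ or more.

The excluded probability is smaller than any power of $\alpha$, so we assume both statements.

Let $\mathcal A_i$ be the translate of $A_r^K$ by $z_i=(0,ir)$. Every $r$-passage meeting $\Lambda_{2KR}$ realizes some $\mathcal A_i$ with $|i|\le3KM$.

Suppose first that two of these events occur with indices more than $5K$ apart. By Lemma 2.3, this has probability at most
$$C(KM)^2\alpha^2\le CK^2\alpha/M .\tag{5.2}$$

Otherwise, consider an $R$-passage $P$ meeting $[-R,R]\times[0,R]$. It contains an $r$-passage, which realizes some $\mathcal A_i$ with $|i|\le KM+1$. All $r$-passages meeting $\Lambda_{2KR}$ then lie in the interior of $\Lambda_s(z_i)$, where $s=7Kr$.

If $M\le100K$, a union bound over $i$ gives probability at most $CKM\alpha\le CK^3\alpha/M$. Assume $M>100K$. Three events then occur in the annulus $\Lambda_R(z_i)\setminus\Lambda_s(z_i)$.

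- $W$: the two rectangles in which the annulus meets the strip $|x|\le r$ are crossed vertically by white paths.
- $B_-$: a black path crosses the annulus and contains a point with $x<-r$.
- $B_+$: a black path crosses the annulus and contains a point with $x>r$.

The event $W$ occurs because neither rectangle contains a passage. For $B_-$, follow $P$ from its left end until it first hits $\Lambda_s(z_i)$. This piece contains no $r$-passage, so it stays in $\{x<r\}$. Its last crossing of the annulus is too long to stay in the strip $|x|\le r$, so it has a point with $x<-r$. The argument for $B_+$ is symmetric.

Condition on the configuration outside the annulus. On $W$, condition also on the leftmost white crossings of the two rectangles and on everything to their left. This decides $B_-$. The event $B_+$ must occur in the remaining region, whose left boundary is white.

Move this boundary to a white wall just left of $x=-r$, and replace $J$ by $1$. Both changes favour black. So the conditional probability of $B_+$ is at most $\pi(2s,R/2)$. The mirror argument shows that $W\cap B_-$ has conditional probability at most $\pi(2s,R/2)$.

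The event $\mathcal A_i$ depends only on $\Lambda_s(z_i)$. Summing over $i$ and using Proposition 3.1, this case contributes at most
$$CKM\cdot\alpha\cdot(K/M)^{2-2\eta}\le CK^3M^{2\eta}\alpha/M\le C\alpha^{1-11\eta/3}/M .$$
Together with (5.2), this proves the claim when $\alpha_0$ is small. ∎

### 5.3 Conclusion: proof of the main theorem

*Point 1.* By Proposition 5.1, choose $r_0$ with $a(r_0)\le\alpha_0$. Set
$$r_{n+1}=r_n\alpha_n^{-1/3},\qquad\alpha_{n+1}=\alpha_n^{4/3-4\eta}.$$
By Proposition 5.2 and induction, $a(r_n)\le\alpha_n=\alpha_0(r_n/r_0)^{-1+12\eta}$. For $r_n\le R\le r_{n+1}$, the same proposition gives
$$a(R)\le\alpha_n^{1-4\eta}\,r_n/R\le CR^{-1+16\eta}.$$

*Point 2.* Let $o$ be the point at time $0$ on whichever of the columns $0$ and $1$ is white. Consider a black circuit around $o$ with diameter between $R$ and $2R$, and put $r=R^{3/4}$. There are two cases.

If the circuit reaches both $x\le-r$ and $x\ge r$, it contains an $r$-passage in $\Lambda_{2R}(o)$. By Point 1 and Lemma 2.2, this has probability at most $C(R/r)\,a(r)\le CR^{-1/3}$.

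Otherwise, the circuit crosses the horizontal line through $o$ within distance $r+1$ of $o$. It then joins $\Lambda_{r+1}(o)$ to $\partial\Lambda_{R/4}(o)$. By RSW for white circuits, this has probability at most $CR^{-c}$.

Both bounds hold given the outside of $\Lambda_{4R}(o)$, and they are summable over dyadic $R$. Circuits of diameter less than $R_0$ are excluded if the column of $o$ has no mark during $[0,R_0]$. Taking $R_0$ large and using FKG, we find $\theta_0>0$ such that for all $\rho$,
$$\mathbb P\big(o\leftrightarrow\partial\Lambda_\rho(o)\text{ in white}\ \big|\ \text{outside of }\Lambda_{8\rho}(o)\big)\ge\theta_0 .\tag{5.3}$$
Letting $\rho\to\infty$ proves Point 2.

*Point 3.* Reveal the loops surrounding $o$ from the outside inwards. Their inner sides are alternately white and black. Given a loop with a white inner side, the boundary conditions inside it are white. So $o$ is connected to that side with probability at least $\theta_0$, in which case no further loop surrounds $o$.

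The expected number of loops surrounding $o$ is therefore at most $2/\theta_0+1$. The number surrounding $(0,0)$ differs from it by at most one. We conclude by (2.1) and the rotation invariance of the singlet ground state.

*Point 4.* With this parity of $L$, both walls are black. Put $r=L^{1-\varepsilon}$, $K=L^\varepsilon/4$ and $T=L^{2-4\varepsilon}$. By Lemma 2.3, (2.3) and Point 1, the probability that an $r$-passage meets the time window $[-T,2T]$ is at most
$$C(T/r)\big(r^{-1+\varepsilon}+e^{-cK}\big)=o(1).$$
So with high probability a white path crosses $[-r,r]\times[-T,2T]$ vertically.

Let $o'=o+(0,T)$. By (5.3), RSW and FKG, the following holds in addition with probability at least $c$. Each of $o$ and $o'$ is connected in white to distance $L/10$, and is surrounded by a white circuit at distance between $L/20$ and $L/10$.

The two points then belong to the same white cluster. Since the walls are black, this cluster is bounded, and its outer loop surrounds both points.

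Let $x$ be the column of $o$ and let $\Delta$ be the gap. Since $\langle M_x\rangle=0$, formula (2.1) and the bound from Point 3 give
$$c\le\langle M_xe^{-T(H-E_0)}M_x\rangle\le e^{-\Delta T}\langle M_x^2\rangle\le Ce^{-\Delta T}.\tag{5.4}$$
Hence $\Delta\le C/T$. As $\varepsilon$ is arbitrary, the theorem is proved. ∎

### 5.4 Dilute impurities

*Proof of Corollary 2.5.* Call the colour of the two walls black, and put $\ell=\lceil1/p\rceil$. Divide $[0,L]$ into cells of length $3\ell$. Call a cell *good* if it contains exactly one impurity, which lies in its middle third and has the parity that favours white.

The probability of being good is bounded below uniformly in small $p$. With probability tending to $1$, there is thus a stretch of $k=\lfloor c_1\log L\rfloor$ consecutive good cells, where $c_1$ does not depend on $p$. Let $x_1<\dots<x_k$ be their impurities. Within this stretch all impurities favour white, so RSW holds there for white.

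Put $r=\ell/2$ and $K=c_2\log\ell$. For $n\in\mathbb Z$ and $10\le i\le k-10$, let
$$B_{i,n}=[x_i-10\ell,\,x_i+10\ell]\times[(n-1)Kr,\,(n+2)Kr].$$
Call $(i,n)$ *bad* if $B_{i,n}$ contains either an $r$-passage across one of the impurity lines, or a black path of vertical extent at least $Kr$.

Condition on the configuration at distance more than $\ell$ from $B_{i,n}$. A black path of that vertical extent has probability at most $Ce^{-cK}$, by (2.3).

For a passage across a given line, removing the other impurities only favours black. A white circuit around $B_{i,n}$, within distance $\ell$ of it, has probability at least $e^{-CK}$. By Lemma 2.2, passages therefore have probability at most $e^{CK}\cdot CK\,a(r)$.

By Theorem 2.4, for $c_2$ small, the conditional probability of being bad is at most $\ell^{-c}$.

A black path that crosses the stretch horizontally must leave each box $B_{i,n}$ whose central part it visits. It leaves either through the top or bottom, or by crossing an impurity strip. It thus produces a $*$-connected chain of at least $k-20$ bad sites. The conditional bound above has finite range in $(i,n)$. A Peierls estimate then shows that such a chain starts at a given site with probability at most $\ell^{-c_3k}$, for $p$ small and $L$ large.

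Take $T=\ell^{c_3k/2}$. With probability at least $\frac12$, a white path crosses the stretch vertically during $[-T,2T]$.

Require also that during $[0,1]$ and during $[T,T+1]$, no white column has a mark and every black column other than the walls has one. This event is white-increasing and has probability at least $e^{-CL}$. Together with the vertical path, it puts $(1,0)$ and $(1,T)$ in the same white cluster.

As in (5.4), FKG gives $e^{-CL}\le e^{-\Delta T}$. Hence
$$\Delta\le CL/T\le L^{-c\log(1/p)}$$
for $p$ small and $L$ large. ∎
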